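\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\U}{{\mathbf U}}
\newcommand{\bu}{{\mathbf u}}
\newcommand{\bH}{{\mathbf H}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Compressible current-vortex sheets in three-dimensional MHD]{A necessary and sufficient condition for the nonlinear stability of three-dimensional compressible current-vortex sheets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
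\begin{abstract}
We study current-vortex sheets in three-dimensional ideal compressible magnetohydrodynamics. Trakhinin proved their local existence when the jump of the velocity lies in an open parallelogram determined by the two magnetic fields. This condition comes from a particular symmetrization and has been known only to be sufficient. We prove that it is also necessary for nonlinear stability, with no exceptional states. Near every planar sheet that violates it we construct exact smooth solutions whose data converge to the sheet in $C^\infty$ and whose fronts become arbitrarily large in $H^5$ in arbitrarily short time. We also show that normal modes do not detect this threshold: an open set of planar sheets satisfies the weak Kreiss--Lopatinski condition and is nevertheless nonlinearly ill-posed. The instability is carried by slow magnetosonic waves, which an arbitrarily weak shear traps next to the sheet and which are amplified at every reflection.
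\end{abstract}
\maketitle

\section{Introduction}\label{intro}

Smooth flows of an ideal compressible plasma in three space dimensions obey the equations of magnetohydrodynamics (MHD)
\begin{equation}\label{MHD}
\begin{cases}
\frac{1}{\rho c^2}Dp+\dv\bu=0,\\
\rho D\bu-(\bH\cdot\nabla)\bH+\nabla q=0,\\
D\bH-(\bH\cdot\nabla)\bu+\bH\dv\bu=0,\\
DS=0,\qquad \dv\bH=0,
\end{cases}
\end{equation}
where $D=\partial_t+\bu\cdot\nabla$. The unknown is $\U=(q,\bu,\bH,S)$, which consists of the total pressure $q=p+\frac12|\bH|^2$, the velocity, the magnetic field and the entropy. We assume that the equation of state $\rho=\rho(p,S)$ is real analytic, as it is for a polytropic gas, and that $\rho>0$ and $c^{-2}:=\rho_p>0$.

We write $\mathbf x=(x_1,x')$. Except in Theorem \ref{thm2}, we work as in \cite{CMST,SWZ,Zhang} in a slab $(-L,L)\times\T^2$, where $\T=\R/2\pi\mathbb Z$ and $L>0$ is arbitrary. A current-vortex sheet is a surface $\Gamma(t)=\{x_1=\varphi(t,x')\}$ together with solutions $\U^\pm$ of \eqref{MHD} in $\Omega^\pm(t)=\{\pm(x_1-\varphi)>0\}$ such that
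\begin{equation}\label{BC}
\begin{gathered}
\partial_t\varphi=\bu^\pm\cdot N,\quad \bH^\pm\cdot N=0,\quad [q]=0\quad\text{on }\Gamma(t),\\
u_1^\pm=H_1^\pm=0\quad\text{on }\{x_1=\pm L\}.
\end{gathered}
\end{equation}
Here $N=(1,-\nabla'\varphi)$ and $[q]=q^+-q^-$. The simplest solutions are the \emph{planar sheets}
\begin{equation}\label{planar}
\varphi=0,\qquad \bar\U^\pm=\big(\bar q,\,(0,\bar v^\pm),\,(0,\bar h^\pm),\,\bar S^\pm\big),
\end{equation}
with constants $\bar q,\bar S^\pm\in\R$ and $\bar v^\pm,\bar h^\pm\in\R^2$. The basic question of the theory is which of them are nonlinearly stable.

Trakhinin \cite{T05} found a secondary symmetrization of \eqref{MHD} for which the boundary conditions are dissipative, provided that
\begin{equation}\label{T}
\big|[\bar v]\times\bar h^\mp\big|<a^\pm\,\big|\bar h^+\times\bar h^-\big|,\qquad a^\pm:=\Big(\rho^\pm+\frac{|\bar h^\pm|^2}{(c^\pm)^2}\Big)^{-1/2},
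\end{equation}
for both signs. Equivalently, the magnetic fields are not collinear and $[\bar v]=\lambda^+\bar h^+-\lambda^-\bar h^-$ with $|\lambda^\pm|<a^\pm$. Local existence was proved by Trakhinin \cite{T09} when \eqref{T} holds at each point of the initial front, and by Chen--Wang \cite{CW} under a more restrictive assumption. More recently, Zhang \cite{Zhang} obtained under \eqref{T} nonlinear estimates that are uniform in the Mach number and in the surface tension. Morando--Secchi--Trebeschi--Yuan \cite{MSTY} proved the existence theorem in two dimensions, under the condition $|[\bar v]|<a^+|\bar h^+|+a^-|\bar h^-|$ given by the same symmetrization.

There are good reasons to expect such conditions to be artifacts of the method, as is argued in \cite{MSTY} for the two-dimensional one. In two dimensions, Wang--Yu \cite{WY} found a larger domain of linear stability. For the two-dimensional Euler equations, Coulombel--Secchi \cite{CS} proved nonlinear stability up to the threshold given by normal modes. For incompressible MHD, a priori estimates were first derived under the incompressible limit of \eqref{T} in \cite{CMST}, and Sun--Wang--Zhang \cite{SWZ} then proved well-posedness in the larger domain given by Syrovatskii's normal mode condition. One would therefore expect the existence theorem of \cite{T09} to extend to the interior of the set of weakly stable states.

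In the present paper we show that this is false: \emph{in three dimensions, condition \eqref{T} is necessary and sufficient for nonlinear stability.} If it fails, the nonlinear problem is ill-posed in the sense of Hadamard, even in $C^\infty$ (Theorems \ref{thm1} and \ref{thm2}). On the other hand, the set of weakly stable states extends across every side of the parallelogram \eqref{T} (Theorem \ref{thm3}). Hence the ill-posedness just outside \eqref{T} is not the Kelvin--Helmholtz instability, and it cannot be seen by freezing the coefficients.

The mechanism is the following. Beyond \eqref{T} there are directions in which forward slow waves on one side of the sheet and backward slow waves on the other side have the same phase speed. The Lopatinski determinant then has a real root, and waves of frequency $k$ near this root are amplified by a power of $k$ when they are reflected. A shear of size $\kappa$ bends a slow wave of normal wave number $\mu k$ back to the sheet after a time $\ell=2\mu/\kappa$. The key observation, Lemma \ref{trap}, is that the direction can be chosen so that the root has $\mu$ arbitrarily small. Thus $\kappa$ and $\ell$ can be small simultaneously, and arbitrarily many derivatives are lost in arbitrarily short time. We then sum a series in the harmonics of a growing mode to obtain exact solutions. This requires resolvent bounds whose power of $k$ does not depend on the background state.

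Several ingredients have precedents. Amplified reflection from a vortex sheet goes back to Miles \cite{Miles}; see \cite{AM,CG} for its mathematical theory. The effect of repeated reflections on weakly stable boundary value problems was studied by Ikawa \cite{I75,I80} for the wave equation with an oblique derivative condition, and \cite{KOP} contains a model problem in a strip with logarithmic growth rates. Reflection modes of compressible shear flows are also familiar in physics; see \cite{CT} and the references therein. The expansion in powers of a growing mode is that of Lyapunov's first method, used in truncated form by Grenier \cite{Grenier}.

The paper is organized as follows. In Section \ref{fixed} we pass to a fixed domain, and in Section \ref{main} we state the main theorems. In Section \ref{linearized} we linearize the problem and choose the basic state. Section \ref{modes} contains the construction of growing modes and the estimates for their harmonics. In Section \ref{exact} we construct exact solutions, and in Section \ref{proof} we prove Theorems \ref{thm1} and \ref{thm2}. Theorem \ref{thm3} is proved in Appendix \ref{app}.

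\section{Reformulation of the Problem in a Fixed Domain}\label{fixed}

Let $e\in\R^2$ be a unit vector, and write $v_e=v\cdot e$ for $v\in\R^2$. The solutions we construct depend on $x'$ only through $y=e\cdot x'$ and have constant entropy $\bar S^\pm$ on each side. We describe them by the displacement $\eta$ of the magnetic surfaces,
\[
x_1=r+\eta(t,r,y),\qquad r\in I^+=[0,L]\quad\text{or}\quad r\in I^-=[-L,0].
\]
We drop the superscripts $\pm$ when both sides are treated alike. The unknowns are $\eta$, $q$ and the tangential fields $v,h\in\R^2$, as functions of $(t,r,y)$. We set
\begin{equation}\label{fields}
\begin{gathered}
D=\partial_t+v_e\partial_y,\qquad B=h_e\partial_y,\qquad \bu=(D\eta,v),\qquad \bH=(B\eta,h),\\
\rho=\rho\big(q-\tfrac12|\bH|^2,\bar S\big),\qquad \mathcal A=\rho D^2\eta-B^2\eta .
\end{gathered}
\end{equation}
Given constants $\bar h^\pm_e\neq0$, consider the problem
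\begin{equation}\label{flux}
\begin{cases}
1+\partial_r\eta=\bar h_e/h_e,\\
\partial_rq+(\bar h_e/h_e)\mathcal A=0,\\
\rho Dv-Bh+(\partial_yq+\mathcal A\,\partial_y\eta)e=0,\\
Dh-\rho^{-1}(D\rho)h-Bv=0,
\end{cases}
\end{equation}
\begin{equation}\label{fluxBC}
[\eta]=[q]=0\quad\text{at }r=0,\qquad \eta=0\quad\text{at }r=\pm L .
\end{equation}

\begin{lemma}\label{equiv}
A smooth solution of \eqref{flux}, \eqref{fluxBC} with $J:=1+\partial_r\eta>0$ defines through \eqref{fields} a solution of \eqref{MHD}, \eqref{BC}, with front $\varphi=\eta|_{r=0}$.
\end{lemma}
\begin{proof}
By the chain rule, the operators $\partial_t+\bu\cdot\nabla$ and $\bH\cdot\nabla$ become $D$ and $B$, and
\[
\dv\bu=J^{-1}DJ+\partial_yv_e,\qquad \dv\bH=J^{-1}\partial_y(Jh_e).
\]
Since $Jh_e=\bar h_e$, we have $\dv\bH=0$. The gradient of $q$ has the normal component $J^{-1}\partial_rq$ and the tangential part $(\partial_yq-J^{-1}\partial_y\eta\,\partial_rq)e$. So the second and third equations in \eqref{flux} give the momentum equation.

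The last equation reads $D(h/\rho)=\rho^{-1}Bv$. Its component along $e$ is $D(h_e/\rho)=(h_e/\rho)\partial_yv_e$. Since $h_e/\rho=\bar h_e/(\rho J)$, this gives $D\rho+\rho\dv\bu=0$. It also says that $D$ commutes with $\rho^{-1}B$, whence $D(H_1/\rho)=\rho^{-1}Bu_1$. Thus $D(\bH/\rho)=\rho^{-1}B\bu$, which is the induction equation. The conditions \eqref{BC} follow from \eqref{fields} and \eqref{fluxBC}.
\end{proof}

The advantage of \eqref{flux} is that its nonlinear terms contain no normal derivatives.

\section{Notations and Main Theorems}\label{main}

\subsection{Notations}
A \emph{Couette sheet} $\hat\U$ is obtained from a planar sheet by replacing $\bar v^\pm$ with $\hat v^\pm(x_1)=\bar v^\pm+x_1b^\pm$, where $b^\pm\in\R^2$ are constant. It is a steady solution of \eqref{MHD}, \eqref{BC}, and planar sheets are the special case $b^\pm=0$. Both $\hat\U^+$ and $\hat\U^-$ are defined in the whole slab. For a solution $(\U,\varphi)$ we can therefore set
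\begin{align*}
\dist_s(\U(t),\hat\U)&=\|\varphi(t)\|_{C^s}+\sum_\pm\|\U^\pm(t)-\hat\U^\pm\|_{C^s(\overline{\Omega^\pm(t)})},\\
\|\U(t)-\hat\U\|_{L^2}&=\sum_\pm\|\U^\pm(t)-\hat\U^\pm\|_{L^2(\Omega^\pm(t))}.
\end{align*}
Smooth means $C^\infty$ up to the boundary on each side. We write $A\lesssim B$ for $A\le CB$, and $A\approx B$ if $A\lesssim B\lesssim A$.

Since our main point is necessity, we use a very weak notion of stability, in the spirit of M\'etivier \cite{Metivier}. It allows any loss of derivatives and any H\"older exponent.

\begin{Definition}\label{defstable}
A planar sheet $\bar\U$ is \emph{nonlinearly stable} if there exist an integer $s\ge1$ and numbers $\alpha\in(0,1]$ and $\delta,T,C>0$ with the following property. For every Couette sheet $\hat\U$ with $\dist_s(\hat\U,\bar\U)\le\delta$, and every smooth solution of \eqref{MHD}, \eqref{BC} on an interval $[0,t_1]\subset[0,T]$ with $\sup_t\dist_s(\U(t),\hat\U)\le\delta$, one has
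\begin{equation}\label{holder}
\|\U(t_1)-\hat\U\|_{L^2}\le C\dist_s(\U(0),\hat\U)^\alpha .
\end{equation}
\end{Definition}

\subsection{Main theorems}

\begin{theorem}\label{thm1}
A planar sheet $\bar\U$ is nonlinearly stable if and only if it satisfies \eqref{T}. Moreover:

{\rm(i)} If \eqref{T} holds, one can take $s=1$ and replace the right-hand side of \eqref{holder} by $C\|\U(0)-\hat\U\|_{L^2}$.

{\rm(ii)} If \eqref{T} fails, there exist smooth solutions $(\U_n,\varphi_n)$ of \eqref{MHD}, \eqref{BC} on intervals $[0,T_n]$ such that
\[
T_n\to0,\qquad \dist_s(\U_n(0),\bar\U)\to0\ \text{ for every }s,\qquad \|\varphi_n(T_n)\|_{H^5(\T^2)}\to\infty .
\]
\end{theorem}

Part (i) is a short consequence of the symmetrization of \cite{T05}. The new content is the necessity of \eqref{T} and part (ii).

The next theorem concerns the problem in $\R^3$ without walls, which is the setting of \cite{T09}. Initial data are \emph{compatible} if $\dv\bH=0$, $\bH^\pm\cdot N=0$ on the front, and the time derivatives at $t=0$ computed from the equations satisfy the conditions on $\Gamma$ to all orders. A smooth solution is \emph{locally unique} if there is a speed $V>0$ such that it coincides, in every truncated cone $\{|\mathbf x-\mathbf x_0|<R-Vt,\ 0\le t\le t_1\}$ within its time of existence, with every smooth solution in that cone that has the same data on the base.

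\begin{theorem}\label{thm2}
Suppose that $\bar\U$ violates \eqref{T}, and let $s\in\mathbb N$ and $\delta>0$. There exist smooth compatible data in $\R^3$, equal to $\bar\U$ for $|\mathbf x|\ge\delta$ and with $\dist_s(\U(0),\bar\U)\le\delta$, which admit no locally unique smooth solution on any time interval $[0,T]$.
\end{theorem}

A planar sheet is \emph{weakly stable} if the problem linearized about it in $\R^3$ has no exponentially growing normal mode. This is the weak Kreiss--Lopatinski condition.

\begin{theorem}\label{thm3}
Let $\bar h^+\times\bar h^-\ne0$ and $[\bar v]=\lambda^+\bar h^+-\lambda^-\bar h^-$, where $|\lambda^\pm|\le a^\pm$ and equality holds for exactly one sign. Then all planar sheets sufficiently close to $\bar\U$ are weakly stable. In particular, there is a nonempty open set of weakly stable planar sheets to which Theorems \ref{thm1}\,{\rm(ii)} and \ref{thm2} apply.
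\end{theorem}

\begin{remark}
For equal densities, Syrovatskii's condition is $\rho\big((\lambda^+)^2+(\lambda^-)^2\big)<2$, whereas \eqref{T} implies $\rho(\lambda^\pm)^2<1$. Between this disc and the inscribed square, the incompressible problem is well-posed \cite{SWZ}, but the compressible problem is ill-posed for every finite sound speed.
\end{remark}

\begin{remark}
The theorems show that \eqref{T} cannot be replaced by any weaker condition on the values of the data on the front. They do not say that the problem is ill-posed near every non-planar datum violating \eqref{T}, since our construction uses a shear of a definite sign. The proof also uses the freedom to rotate the wave vector, so it does not assert that the condition of \cite{MSTY} is necessary for two-dimensional perturbations.
\end{remark}

\section{Linearized Problem}\label{linearized}

\subsection{The linearized equations}
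We consider Couette sheets of the form
\begin{equation}\label{couette}
\hat v^+=\bar v^+-\kappa x_1e,\qquad \hat v^-=\bar v^-,\qquad \bar h^\pm_e\ne0,
\end{equation}
and we set $w=\bar v^-_e-\bar v^+_e$. After a Galilean transformation, $\bar v^+_e=0$. In \eqref{flux} we put $q=\bar q+\dot q$, $v=\hat v(r)+\dot v$, $h=\bar h+\dot h$, and
\[
W=(\partial_t\eta,\partial_y\eta,\dot q,\dot v,\dot h).
\]
We keep the linear terms on the left-hand side. The right-hand side is then $\mathcal N_0(W)$ in the first equation and
\begin{equation}\label{N}
\mathcal N(W)=\mathcal N_1(r,W)\partial_tW+\mathcal N_2(r,W)\partial_yW
\end{equation}
in the others. The functions $\mathcal N_i$ are analytic near $W=0$ and polynomial in $r$, with $\mathcal N_0=O(|W|^2)$ and $\mathcal N_1,\mathcal N_2=O(|W|)$.

From now on $\rho$ and $c$ denote the constant values of the basic state. For perturbations proportional to $\exp(i\xi y-i\omega t)$, the linear problem with sources $f_0$ and $f=(f_1,f_2,f_3)$ is
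\begin{equation}\label{lin}
\begin{cases}
\eta'+\dot h_e/\bar h_e=f_0,\\
\dot q'-(\rho\tau^2-\bar h_e^2\xi^2)\eta=f_1,\\
-i\rho\tau\dot v-i\xi\bar h_e\dot h+i\xi\dot q\,e=f_2,\\
-i\tau(\dot h-\varrho\bar h)-i\xi\bar h_e\dot v=f_3 .
\end{cases}
\end{equation}
Here $'=\partial_r$, $\varrho=(\dot q-\bar h\cdot\dot h)/(\rho c^2)$, $\tau^+=\omega+\kappa\xi r$ and $\tau^-=\omega-w\xi$.

On each side we introduce the speeds
\[
c_0^2=c^2+\frac{|\bar h|^2}{\rho},\qquad c_a=\frac{|\bar h_e|}{\sqrt\rho},\qquad c_t=\frac{c\,c_a}{c_0}=a|\bar h_e|,
\]
and the slow and fast speeds $0\le c_s\le c_f$ in the direction $e$. The squares of the latter are the roots of $Z^2-c_0^2Z+c^2c_a^2$. One has
\begin{equation}\label{speeds}
c_t\le c_s\le c_a\le c_f\le c_0,\qquad c_s=c\,c_a/c_f .
\end{equation}
Moreover $0<c_t<c_s$ if $\bar h_e\neq0$, and $c_s<c_a$ if in addition $\bar h$ is not parallel to $e$.

If $\tau^2\notin\{0,c_t^2\xi^2,c_a^2\xi^2\}$, the last two equations in \eqref{lin} determine $\dot v$ and $\dot h$. Indeed, for $f_2=f_3=0$ they give
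\begin{gather*}
\varrho=\frac{\tau^2\dot q}{\rho c_0^2(\tau^2-c_t^2\xi^2)},\qquad \rho(\tau^2-c_a^2\xi^2)\dot h=\rho\tau^2\varrho\bar h-\xi^2\bar h_e\dot q\,e,\\
\rho\tau\dot v=\xi(\dot q\,e-\bar h_e\dot h).
\end{gather*}
The homogeneous system thus reduces to
\begin{equation}\label{ode}
\eta'=Q\dot q,\qquad \dot q'=P\eta,
\end{equation}
where $P=\rho(\tau^2-c_a^2\xi^2)$ and
\begin{equation}\label{Q}
\begin{split}
Q&=\frac{(\tau^2-c_s^2\xi^2)(c_f^2\xi^2-\tau^2)}{\rho c_0^2(\tau^2-c_t^2\xi^2)(\tau^2-c_a^2\xi^2)}\\
&=\frac{\beta_1\xi^2}{\tau^2-c_t^2\xi^2}+\frac{\beta_2\xi^2}{\tau^2-c_a^2\xi^2}-\frac1{\rho c_0^2}.
\end{split}
\end{equation}
The constants $\beta_1,\beta_2$ are nonnegative by \eqref{speeds}.

\subsection{The Lopatinski determinant}
For $\Im\sigma>0$ and $Z=\sigma^2$ we define, with principal square roots,
\begin{equation}\label{mG}
m(\sigma)=\frac{(c_s^2-Z)^{1/2}(c_f^2-Z)^{1/2}}{c_0\,(c_t^2-Z)^{1/2}},\qquad G(\sigma)=\frac{\rho(c_a^2-Z)}{m(\sigma)} .
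\end{equation}
By \eqref{speeds}, $\Re m>0$. If $\Im\sigma\to\infty$ with $\Re\sigma$ bounded, then $m\sim-i\sigma/c_0$ and $G\sim-i\rho c_0\sigma$. For $\xi>0$ and $\sigma=\tau/\xi$ we have $Q=-m/G$ and $P=-\xi^2mG$.

When $\kappa=0$, the decaying solutions of \eqref{ode} are proportional to $\exp(-\xi m|r|)$ and satisfy $\dot q=\pm G\xi\eta$. So the growing normal modes of the planar sheet correspond to the zeros $z=\omega/\xi$, $\Im z>0$, of
\begin{equation}\label{lop}
\Delta_0(z)=G^+(z)+G^-(z-w).
\end{equation}
This is the classical dispersion relation \cite{Fejer}. It remains valid if $\bar h_e=0$. In that case the first line of \eqref{lin} is replaced by the linearized continuity equation $\eta'=\xi\dot v_e/\tau-\varrho$.

The functions $m$ and $G$ extend holomorphically across the real intervals on which $c_t<|\sigma|<c_s$ or $c_s<|\sigma|<c_a$. On the latter they are positive. On the former, which we call the \emph{slow bands},
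\begin{equation}\label{band}
\begin{gathered}
m=i\,\mathrm{sgn}(\sigma)\,\mu,\qquad G=-i\,\mathrm{sgn}(\sigma)\,\frac{\rho(c_a^2-\sigma^2)}{\mu},\\
\mu:=\Big(\frac{(c_s^2-\sigma^2)(c_f^2-\sigma^2)}{c_0^2(\sigma^2-c_t^2)}\Big)^{1/2}.
\end{gathered}
\end{equation}
Logarithmic differentiation gives
\begin{equation}\label{group}
\Big|\frac{d\mu}{d\sigma}\Big|\ge\mu\Big(\frac{|\sigma|}{c_s^2-\sigma^2}+\frac{|\sigma|}{c_f^2-\sigma^2}\Big)\ge\frac{2|\sigma|}{c_0(\sigma^2-c_t^2)^{1/2}}\ge\frac2{c_0}.
\end{equation}

\subsection{The basic state}

\begin{Definition}\label{deftrap}
The Couette sheet \eqref{couette} is \emph{trapping} if $e$ is parallel to a vector of $\mathbb Z^2$ and there is a real number $z_0$ such that
\begin{gather}
c_t^+<z_0<c_s^+,\qquad c_t^-<w-z_0<c_s^-,\qquad \Delta_0(z_0)=0,\label{root}\\
c_s^+<z_0+\kappa L<c_a^+,\qquad \ell:=\frac{2\mu^+(z_0)}{\kappa}\le\frac{L}{c_0^-}.\label{turn}
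\end{gather}
We call $\ell$ the \emph{return time}.
\end{Definition}

\begin{lemma}\label{trap}
If $\bar\U$ violates \eqref{T}, it is the limit of a sequence of trapping Couette sheets whose return times tend to zero, possibly after the reflection $x_1\mapsto-x_1$.
\end{lemma}
\begin{proof}
It suffices to find planar sheets arbitrarily close to $\bar\U$, rational directions $e$ and numbers $z_0$ such that \eqref{root} holds, $c_s^+<c_a^+$, and
\[
\epsilon:=\frac{\mu^+(z_0)+c_s^+-z_0}{c_a^+-c_s^+}
\]
is arbitrarily small. Indeed, $\kappa=\sqrt\epsilon\,(c_a^+-c_s^+)$ is then small and satisfies \eqref{turn} with $\ell\le2\sqrt\epsilon$. By \eqref{band}, the equation in \eqref{root} is equivalent to
\begin{equation}\label{moduli}
|G^+(z_0)|=|G^-(z_0-w)| .
\end{equation}

Since \eqref{T} fails, after exchanging the sides if necessary there is a unit vector $e^0$ with
\[
\bar h^+\cdot e^0=0,\qquad w(e^0)\ge c_t^-(e^0).
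\]
If $\bar h^+\times\bar h^-=0$, we take $e^0$ orthogonal to both fields. We distinguish two cases.

\smallskip
\noindent\textbf{Case A:} $w(e^0)<c_s^-(e^0)$. Then the fields are not collinear, so $\bar h^+\ne0$. After an arbitrarily small change of $\bar v^-$ we have $c_t^-(e^0)<w(e^0)<c_s^-(e^0)$. Let $e\to e^0$ through rational directions different from $e^0$. Then $c_a^+\to0$ and $c_f^+\to c_0^+$, and \eqref{speeds} gives
\begin{equation}\label{thin}
\frac{c_s^+-c_t^+}{c_a^+}\to0,\qquad \frac{c_a^+-c_s^+}{c_a^+}\to1-\frac{c^+}{c_0^+}>0 .
\end{equation}
As $z$ runs through $(c_t^+,c_s^+)$, the number $w-z$ stays in a fixed compact part of the slow band of the other side. Hence $|G^-(z-w)|$ stays between two positive constants, while $|G^+(z)|$ goes from $0$ to $\infty$. So \eqref{moduli} has a solution $z_0$, and by \eqref{band} it satisfies $\mu^+(z_0)=O((c_a^+)^2)$. Together with \eqref{thin} this gives $\epsilon\to0$.

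\smallskip
\noindent\textbf{Case B:} $w(e^0)\ge c_s^-(e^0)$. The continuous function $w-c_s^+-c_s^-$ of the direction is nonnegative at $e^0$ and nonpositive in a direction orthogonal to $[\bar v]$. Hence it vanishes at some $e^*$. By a small perturbation we make both fields nonzero. We choose a rational direction $e$ close to $e^*$ which is neither parallel nor orthogonal to either field. Then $0<c_t<c_s<c_a$ on both sides. By continuity, a small change of $\bar v^-$ achieves
\[
w=c_s^++c_s^--\delta
\]
for any sufficiently small $\delta>0$. As $z$ increases from $c_s^+-\delta$ to $c_s^+$, the number $w-z$ decreases from $c_s^-$ to $c_s^--\delta$, and $|G^+(z)|/|G^-(z-w)|$ goes from $0$ to $\infty$. So \eqref{moduli} has a solution $z_0\in(c_s^+-\delta,c_s^+)$. Letting $\delta\to0$ with $e$ and the fields fixed, we obtain $\epsilon\to0$.
\end{proof}

\section{Growing Modes and Estimates for the Linearized Problem}\label{modes}

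In this section and the next we fix a trapping Couette sheet. All constants may depend on it, but the powers of the frequency will not. We also fix a small $d>0$ and a large $\gamma_0$, which are adjusted in the proofs. We call $(\omega,\xi)$ \emph{admissible} if
\[
\xi\ge0,\qquad |\Re\omega-z_0\xi|\le d\xi,\qquad \gamma:=\Im\omega\ge\gamma_0,
\]
and we set $\Lambda=|\omega|+\xi$.

\subsection{The energy estimate}
By \eqref{root} and \eqref{turn}, at admissible frequencies
\[
|\tau|\approx|\tau\pm c_t\xi|\approx|\tau\pm c_a\xi|\approx\Lambda
\]
on both sides, for all $r$ in a fixed complex neighborhood of $I^\pm$. Therefore \eqref{lin} is equivalent to a system for $Y=(\Lambda\eta,\dot q)$,
\begin{equation}\label{Y}
Y'=\Lambda\begin{pmatrix}0&Q\\ \Lambda^{-2}P&0\end{pmatrix}Y+F,
\end{equation}
where the matrix is bounded and
\begin{equation}\label{F}
|F|\lesssim\Lambda|f_0|+|f|,\qquad |W|\lesssim|Y|+\Lambda^{-1}|f| .
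\end{equation}

\begin{lemma}\label{energy}
Let $(\omega,\xi)$ be admissible. Let $Y$ solve \eqref{Y} on $I^\pm$ with $\eta(\pm L)=0$, and set $E=\Im(\dot q\,\overline{\tau\eta})$. Then
\begin{equation}\label{sup}
\sup_{I^\pm}|Y|\lesssim(\Lambda/\gamma)^{1/2}\Big(|E(0)|^{1/2}+\gamma^{-1}\sup_{I^\pm}|F|\Big).
\end{equation}
\end{lemma}
\begin{proof}
We have $|E|\lesssim|Y|^2$ and
\[
E'=\Im(P\bar\tau)|\eta|^2-\Im(\tau Q)|\dot q|^2+\tau'\Im(\dot q\bar\eta)+O(|F||Y|).
\]
Here $\Im(P\bar\tau)=\gamma\rho(|\tau|^2+c_a^2\xi^2)$. Since $\Im\frac{\tau}{\tau^2-b^2}<0$ for real $b$, formula \eqref{Q} gives $-\Im(\tau Q)\ge\gamma/(\rho c_0^2)$. The third term is $O(|Y|^2)$. So for large $\gamma_0$ we have $\gamma|Y|^2\le CE'+C|F||Y|$ with suitable constants.

Given $r_0\in I^\pm$, let $\chi=\exp(-\theta\gamma|r-r_0|)$ with a small constant $\theta>0$. We multiply by $\chi^2$, integrate by parts and absorb the term containing $\chi'$. This gives
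\[
\gamma\|\chi Y\|_{L^2}^2\lesssim|E(0)|+\gamma^{-1}\|\chi F\|^2_{L^2},\qquad \|\chi F\|_{L^2}^2\lesssim\gamma^{-1}\sup|F|^2 .
\]
The one-dimensional Sobolev inequality and \eqref{Y} give $|Y(r_0)|^2\lesssim\Lambda\|\chi Y\|_{L^2}^2+\Lambda^{-1}\|\chi F\|^2_{L^2}$. Since $\gamma\le\Lambda$, estimate \eqref{sup} follows.
\end{proof}

In particular, on each side the problem with $\eta(0)=\eta(\pm L)=0$ has at most one solution, and hence exactly one. Likewise there is exactly one solution $(\eta_*^\pm,q_*^\pm)$ of \eqref{ode} with $\eta_*^\pm(0)=1$ and $\eta_*^\pm(\pm L)=0$. For $\xi>0$ and $z=\omega/\xi$ we define
\[
\mathcal G^\pm(z,\xi)=\pm q_*^\pm(0)/\xi,\qquad \Delta(z,\xi)=\mathcal G^++\mathcal G^-=[q_*]/\xi .
\]
These functions are holomorphic in $z$, and the zeros of $\Delta$ give growing modes of the Couette sheet.

\subsection{The reflected wave}

\begin{lemma}\label{wkb}
There are real numbers $\theta(\xi)$ such that, with
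\[
\mathcal E(z,\xi)=\exp\Big(i\theta(\xi)+\frac{2\xi}{\kappa}\int_{z_0}^zm^+(\sigma)\,d\sigma\Big),
\]
the following holds at admissible frequencies with $\xi$ large. If $\Im z\le d$, then $|\mathcal E|\le \exp(-\frac34\ell\gamma)$ and
\begin{equation}\label{near}
\Delta=\Delta_0(z)-2G^+(z)\mathcal E+O\big(\exp(-\tfrac32\ell\gamma)+\xi^{-1}\big).
\end{equation}
If $\Im z\ge d$, then
\begin{equation}\label{far}
\Delta=\Delta_0(z)+O(|z|/\xi).
\end{equation}
In both cases $|\mathcal G^\pm|\lesssim|z|$.
\end{lemma}
\begin{proof}
On $I^-$ the coefficients are constant, and
\[
\mathcal G^-=G^-(z-w)\coth\big(\xi L\,m^-(z-w)\big).
\]
If $\Im z\le d$ and $d$ is small, then $\Re m^-\ge\Im z/c_0^-$ by \eqref{group}. By \eqref{turn}, the hyperbolic cotangent is then $1+O(\exp(-2\ell\gamma))$. If $\Im z\ge d$, then $\Re m^-\gtrsim1$, and it is $1+O(\xi^{-1})$.

We turn to $I^+$ and omit the superscript. Put $\nu=\xi/\kappa$. As a function of $\sigma=z+\kappa r$, the vector $X=(\xi\eta_*,q_*)$ solves
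\begin{equation}\label{X}
\frac{dX}{d\sigma}=-\nu\begin{pmatrix}0&m/G\\ mG&0\end{pmatrix}X .
\end{equation}
The matrix does not depend on $z$. It is trace-free, holomorphic in the strip $c_t<\Re\sigma<c_a$, and real for real $\sigma$. So $X$ extends to this strip.

For $\Im\sigma\ge0$, $\sigma\ne c_s$, write $X=X_1(1,G)+X_2(1,-G)$, and put $R=X_2/X_1$ and $g=\frac1{2G}\frac{dG}{d\sigma}$. Then
\begin{equation}\label{X12}
\frac{dX_1}{d\sigma}=-\nu mX_1-g(X_1-X_2),\qquad \frac{dX_2}{d\sigma}=\nu mX_2+g(X_1-X_2),
\end{equation}
and therefore
\begin{equation}\label{ric}
\begin{gathered}
\frac{dR}{d\sigma}=2\nu mR+g(1-R^2),\qquad R(z+\kappa L)=-1,\\
\mathcal G^+=G(z)\frac{1-R(z)}{1+R(z)} .
\end{gathered}
\end{equation}
Call a segment from $\sigma'$ to $\sigma''$ \emph{contracting} if along it $|g|\lesssim1$ and $-\Re(m\,d\sigma)\gtrsim|d\sigma|$. If $|R(\sigma')|\le1$, Duhamel's formula and a continuity argument show that, for large $\xi$, along such a segment
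\begin{equation}\label{contract}
R(\sigma)=R(\sigma')\exp\Big(2\nu\int_{\sigma'}^{\sigma}m\Big)+O(\xi^{-1}).
\end{equation}
If $\Im z\ge d$, the segment from $z+\kappa L$ to $z$ is contracting. Then $R(z)=O(\xi^{-1})$, which proves \eqref{far}. For $\Im z\le d$ we proceed in two steps.

\smallskip
\noindent\emph{Step 1: comparison with a real solution.} Fix $\sigma_1\in(c_s,z_0+\kappa L)$. Let $X^\circ$ be the solution of \eqref{X} with $X^\circ(\sigma_1)=(1,G(\sigma_1))$, and let $R^\circ$ be the corresponding ratio. This solution is real on the real axis and does not depend on $z$.

For small $d$ the segment from $z+\kappa L$ to $\sigma_1$ is contracting, so $R(\sigma_1)=O(\xi^{-1})$. For small $\delta>0$ the segment from $\sigma_1$ to $c_s+\delta$ is also contracting, so $R$ and $R^\circ$ are bounded on it. Their difference satisfies
\[
\frac{d}{d\sigma}(R-R^\circ)=\big(2\nu m-g(R+R^\circ)\big)(R-R^\circ).
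\]
Hence the quantity $\Theta=|\det(X,X^\circ)|/(|X||X^\circ|)$ satisfies $\Theta(c_s+\delta)\le C_\delta \exp(-c_1\xi)$, where $c_1>0$ does not depend on $\delta$ or $d$.

The solution operator of \eqref{X} from $c_s+\delta$ to $c_s-\delta$ has norm at most $\exp(C_1\delta\xi)$, and the one from $z_0$ to $z$ has norm at most $\exp(C_1d\xi)$. Here $C_1$ does not depend on $\delta$ or $d$. From $c_s-\delta$ to $z_0$ the norm is at most $C_\delta$, by \eqref{X12}, because $m$ is imaginary there. A $2\times2$ matrix of determinant one increases $\Theta$ at most by the square of its norm. Fixing $\delta$ and $d$ small, we conclude that $\Theta(z)\lesssim \exp(-c_1\xi/2)$.

\smallskip
\noindent\emph{Step 2: the real solution near $z_0$.} For real $\sigma$ near $z_0$, the vector $X^\circ$ is real and $G$ is imaginary. Thus $X_2^\circ=\overline{X_1^\circ}$ and $|R^\circ|=1$. Define $\theta(\xi)$ by $R^\circ(z_0)=\exp(i\theta(\xi))$. By \eqref{ric},
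\begin{gather*}
\frac{d}{d\sigma}\log R^\circ=2\nu m+g\big((R^\circ)^{-1}-R^\circ\big),\\
(R^\circ)^{\pm1}=\pm\frac1{2\nu m}\frac{d}{d\sigma}(R^\circ)^{\pm1}+O(\xi^{-1}).
\end{gather*}
An integration by parts gives $R^\circ(\Re z)=\mathcal E(\Re z,\xi)+O(\xi^{-1})$. The vertical segment from $\Re z$ to $z$ is contracting, since $m$ is close to $i\mu(z_0)$ on it. So \eqref{contract} and Step 1 yield
\[
R(z)=\mathcal E(z,\xi)+O(\xi^{-1}).
\]
Finally,
\begin{equation}\label{modE}
|\mathcal E(z,\xi)|=\exp\Big(-\frac{2\xi}{\kappa}\int_0^{\Im z}\Im m(\Re z+i\lambda)\,d\lambda\Big),\qquad \frac{2}{\kappa}m(z_0)=i\ell .
\end{equation}
For small $d$ this gives the bound on $\mathcal E$, and then $|R(z)|\le\frac12$ for large $\gamma_0$. Expanding the last formula in \eqref{ric} proves \eqref{near} and the bound on $\mathcal G^+$.
\end{proof}

\subsection{Growing modes}
In what follows $k$ is a large number with $ke\in\mathbb Z^2$, and
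\[
\varepsilon_k=k^{-1/20}.
\]
We place the growing mode slightly away from the root $z_0$. This reduces the amplification, but it keeps all harmonics away from the other zeros of $\Delta_0$.

\begin{lemma}\label{mode}
Along a sequence $k\to\infty$ there are zeros $z_k\to z_0$ of $\Delta(\cdot,k)$ such that
\begin{equation}\label{gammak}
\gamma_k:=k\Im z_k=(1+o(1))\frac{\log k}{20\,\ell},\qquad |\Delta_0(\Re z_k)|\approx\varepsilon_k .
\end{equation}
\end{lemma}
\begin{proof}
The function $\Delta_0$ is holomorphic near $z_0$, vanishes there, and is not identically zero. So there are real $x_k\to z_0$ with $|\Delta_0(x_k)|=\varepsilon_k$. By \eqref{modE} there are $y_k>0$ with $|\mathcal E(x_k+iy_k,k)|=\varepsilon_k$, and $ky_k=(1+o(1))(20\ell)^{-1}\log k$.

Put $z=x_k+iy_k+\zeta/k$ with $\zeta$ bounded. The error term in \eqref{near} is then $o(\varepsilon_k)$, and so is $\Delta_0(z)-\Delta_0(x_k)$. Along a subsequence we obtain
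\[
\varepsilon_k^{-1}\Delta(z,k)\to A_1-2G^+(z_0)A_2\exp(i\ell\zeta),\qquad |A_1|=|A_2|=1,
\]
locally uniformly in $\zeta\in\mathbb C$. The limit is nonconstant and has zeros. By Hurwitz's theorem, $\Delta(\cdot,k)$ has a zero $z_k=x_k+iy_k+O(1/k)$, and \eqref{gammak} follows.
\end{proof}

\subsection{Estimate of the harmonics}
For integers $n\ge1$ and $|j|\le n$ we set
\[
\omega_{j,n}=jk\Re z_k+in\gamma_k,\qquad \xi_j=jk .
\]
For $j\ge0$ and large $k$ these frequencies are admissible, and $n\le\gamma\le\Lambda\lesssim nk$. Negative $j$ are treated by complex conjugation.

For a pair $f=(f^+,f^-)$ of holomorphic functions, let $|f|_n$ be the supremum of $|f^\pm|$ over the complex points $r$ at distance less than $1/(nk)$ from $I^\pm$. By Gr\"onwall's lemma, solutions of \eqref{Y} at the frequency $(\omega_{j,n},\xi_j)$ satisfy
\begin{equation}\label{complex}
|Y|_n\lesssim\sup_{I^\pm}|Y|+(nk)^{-1}|F|_n .
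\end{equation}
Let $W_*$ be the vector $W$ of the mode of Lemma \ref{mode}, normalized by $\eta(0)=1/k$. Then $|Y(0)|\lesssim1$ by Lemma \ref{wkb}, and \eqref{sup} and \eqref{complex} give
\begin{equation}\label{primary}
|W_*|_1\lesssim k^{1/2}.
\end{equation}

\begin{lemma}\label{harm}
Let $k$ be large, $n\ge2$ and $|j|\le n$. At the frequency $(\omega_{j,n},\xi_j)$, problem \eqref{lin}, \eqref{fluxBC} has a unique solution, and uniformly in $j,n,k$,
\begin{equation}\label{resolvent}
n|W|_n\lesssim k^{3/2}\big(nk|f_0|_n+|f|_n\big).
\end{equation}
\end{lemma}
\begin{proof}
We may assume $j\ge0$. We first show that
\begin{equation}\label{nonres}
|q_*^\pm(0)|\lesssim\Lambda,\qquad |[q_*]|\gtrsim k^{-1/2}\Lambda .
\end{equation}
If $j=0$, the coefficients are constant and $\pm q_*^\pm(0)=\rho c_0\gamma\coth(\gamma L/c_0)$, which gives \eqref{nonres}. Let $j\ge1$, so that $z=\Re z_k+in\gamma_k/(jk)$ and $\Lambda\approx\xi|z|$. The first bound is contained in Lemma \ref{wkb}. The second amounts to $|\Delta|\gtrsim k^{-1/2}|z|$.

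Suppose that $\Im z\le d$. Let $p\ge1$ be the multiplicity of the zero $z_0$. For small $d$,
\[
|\Delta_0(z)|\approx|z-z_0|^p\ge|\Re z_k-z_0|^p\approx\varepsilon_k .
\]
Since $\gamma\ge2\gamma_k$, Lemma \ref{wkb} gives $|\Delta-\Delta_0|\lesssim \exp(-\frac32\ell\gamma_k)+k^{-1}=o(\varepsilon_k)$. Hence $|\Delta|\gtrsim\varepsilon_k$.

Suppose that $\Im z\ge d$. As $\Im z\to\infty$ we have $\Delta_0\sim-i(\rho^+c_0^++\rho^-c_0^-)z$. So $\Delta_0$ has finitely many zeros in the half-strip $|\Re z-z_0|\le d$, $\Im z\ge d$. They are zeros of the rational function $G^+(z)^2-G^-(z-w)^2$, whose numerator has degree at most $10$. This function is not identically zero: otherwise the nonconstant rational function $(G^+)^2$ would be even about both $0$ and $w>0$, and hence periodic. So each zero has multiplicity at most $10$.

Now $\Re z_k\to z_0$ and $|\Re z_k-z_0|\gtrsim\varepsilon_k$. Therefore $z$ is at distance $\gtrsim\varepsilon_k$ from each zero, whether or not the real part of that zero equals $z_0$. It follows that $|\Delta_0(z)|\gtrsim\varepsilon_k^{10}|z|=k^{-1/2}|z|$. By \eqref{far}, this proves \eqref{nonres}.

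To solve the problem, let $Y_D$ be the solution of \eqref{Y} on each side with $\eta(0)=\eta(\pm L)=0$. By Lemma \ref{energy}, $\sup|Y_D|\lesssim k^{1/2}n^{-1}\sup|F|$. There is exactly one multiple $Y_H$ of $(\Lambda\eta_*,q_*)$ that cancels the jump of the pressure. By \eqref{nonres} it satisfies $|Y_H(0)|\lesssim k^{1/2}\sup|Y_D|$, and by Lemma \ref{energy}, $\sup|Y_H|\lesssim k^{1/2}|Y_H(0)|$. Thus $Y=Y_D+Y_H$ obeys
\[
n\sup|Y|\lesssim k^{3/2}\sup|F| .
\]
Estimate \eqref{resolvent} now follows from \eqref{F} and \eqref{complex}.
\end{proof}

\section{Construction of Exact Solutions}\label{exact}

The factor $n$ gained in \eqref{resolvent} compensates for the derivative in \eqref{N}. We can therefore solve the nonlinear problem by a contraction argument.

\begin{theorem}\label{thmexact}
Let $\hat\U$ be a trapping Couette sheet, and let $k,\gamma_k$ be as in Lemma \ref{mode}, with $k$ large. There is a smooth solution of \eqref{MHD}, \eqref{BC} on $-\infty<t\le0$, which depends on $x'$ only through $y$ and is $2\pi/k$-periodic in $y$, such that
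\begin{align}
\dist_s(\U(t),\hat\U)&\le C_s\,k^{s-3}\exp(\gamma_kt)\quad\text{for every }s,\label{up}\\
\|\U(t)-\hat\U\|_{L^2}&\ge k^{-5}\exp(\gamma_kt),\label{low}\\
\|\partial_y^5\varphi(0)\|_{L^2(\T^2)}&\gtrsim k^{1/4}.\label{front}
\end{align}
The constants do not depend on $k$ or $t$.
\end{theorem}
\begin{proof}
For $i=0,1$, let $\mathbb A^i$ be the Banach space of series
\[
f=\sum_{n\ge1}\sum_{|j|\le n}f_{j,n}(r)\exp\big(\sqrt{-1}\,(\xi_jy-\omega_{j,n}t)\big),\qquad \|f\|_i=\sum_{j,n}2^nn^i|f_{j,n}|_n<\infty,
\]
that satisfy the reality condition $f_{-j,n}(r)=\overline{f_{j,n}(\bar r)}$. The indices $(j,n)$ add under multiplication, and the complex neighborhoods shrink as $n$ grows. Hence
\[
\|fg\|_0\le\|f\|_0\|g\|_0,\qquad \|fg\|_1\le2\|f\|_1\|g\|_1,\qquad \|\partial_tf\|_0+\|\partial_yf\|_0\lesssim k\|f\|_1 .
\]

Let $W$ belong to a small ball of $\mathbb A^1$ whose radius does not depend on $k$. By analyticity, $\mathcal N_0(W)\in\mathbb A^1$ and $\mathcal N(W)\in\mathbb A^0$, and both contain only terms with $n\ge2$. Let $\mathcal T(W)$ be obtained by applying Lemma \ref{harm} to each term, with $f_0=\mathcal N_0(W)$ and $f=\mathcal N(W)$. Then $\mathcal T(0)=0$, and by \eqref{resolvent},
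\[
\|\mathcal T(W)-\mathcal T(\tilde W)\|_1\lesssim k^{5/2}\big(\|W\|_1+\|\tilde W\|_1\big)\|W-\tilde W\|_1 .
\]
Let $W^{(1)}$ be the series whose only terms are $W^{(1)}_{1,1}=k^{-15/4}W_*$ and its conjugate. By \eqref{primary}, $\|W^{(1)}\|_1\lesssim k^{-13/4}$. For large $k$ the map $W\mapsto W^{(1)}+\mathcal T(W)$ is a contraction of the ball of radius $2\|W^{(1)}\|_1$. Its fixed point satisfies
\begin{equation}\label{fp}
\|W\|_1\lesssim k^{-13/4},\qquad \|W-W^{(1)}\|_1\lesssim k^{-4}.
\end{equation}
By construction, the first two components of $W$ are the derivatives $\partial_t\eta$ and $\partial_y\eta$ of a series $\eta$ with $\|\eta\|_1\lesssim\|W\|_1$, and \eqref{flux}, \eqref{fluxBC} hold term by term.

By Cauchy's inequalities and the weight $2^n$, the series converge with all derivatives for $t\le0$ and $r\in I^\pm$, and
\[
|\partial_{t,r,y}^\beta(\eta,W)|\le C_\beta\,k^{|\beta|-3}\exp(\gamma_kt).
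\]
So Lemma \ref{equiv} applies. After all variables are multiplied by $k$, the change of variable $x_1=r+\eta$ differs from the identity by $O(k^{-2})$ in every $C^s$ norm. Moreover $\U-\hat\U$ is a smooth function of $(r,\eta,W)$ that vanishes for $(\eta,W)=0$. This proves \eqref{up}.

Let $\psi(t,r)$ be the Fourier coefficient of $\partial_y\eta$ at the frequency $k$. By \eqref{fp} and the normalization of $W_*$,
\[
|\psi(t,0)|\ge\tfrac12k^{-15/4}\exp(\gamma_kt),\qquad |\partial_r\psi(t,r)|\lesssim k^{-9/4}\exp(\gamma_kt).
\]
The first inequality gives \eqref{front}. Together they show that $|\psi|\ge\frac14k^{-15/4}\exp(\gamma_kt)$ on an interval of length $\approx k^{-3/2}$. Since $H_1=h_e\partial_y\eta$ and $\hat H_1=0$, we get $\|\U(t)-\hat\U\|_{L^2}\gtrsim k^{-9/2}\exp(\gamma_kt)$, and \eqref{low} follows.
\end{proof}

\section{Proof of the Main Results}\label{proof}

\subsection{Proof of Theorem \ref{thm1}: ill-posedness}
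Suppose that \eqref{T} fails. Let $\hat\U_n\to\bar\U$ be the trapping Couette sheets of Lemma \ref{trap}, with return times $\ell_n\to0$. Put $T_n=\sqrt{\ell_n}$, and let $s_n$ be the integer part of $1/(21\sqrt{\ell_n})$, so that $s_n\to\infty$.

For fixed $n$ and large $k$, \eqref{gammak} gives $\exp(-\gamma_kT_n)\le k^{-s_n}$. By \eqref{up} and \eqref{front} we can choose $k=k_n\ge n$ so large that the solution of Theorem \ref{thmexact} satisfies
\[
\dist_{s_n}(\U(-T_n),\hat\U_n)\le\frac1n,\qquad \|\varphi(0)\|_{L^\infty}\le\frac1n,\qquad \|\partial_y^5\varphi(0)\|_{L^2}\ge n .
\]
Translating time by $T_n$ proves (ii).

Next suppose that Definition \ref{defstable} were satisfied with some $s,\alpha,\delta,T,C$. Choose $M$ with $\alpha(M-s)>s+5$. Fix $n$ such that $\dist_s(\hat\U_n,\bar\U)\le\delta$ and $21M\ell_n\le T$. Define $t'<t''<0$ by $\exp(\gamma_kt')=k^{-M}$ and $\exp(\gamma_kt'')=k^{-s}$. For large $k$ we have $t''-t'\le T$, and by \eqref{up} the solution stays within $\delta$ of $\hat\U_n$ on $[t',t'']$. Then \eqref{holder}, \eqref{up} and \eqref{low} give
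\[
k^{-s-5}\lesssim k^{-\alpha(M-s)},
\]
which is false for large $k$. Hence $\bar\U$ is not nonlinearly stable.

\subsection{Proof of Theorem \ref{thm1}: stability}
We recall the symmetrization of \cite{T05,T09}. Let $E_p,E_u,E_H$ be the left-hand sides of the first three equations in \eqref{MHD}. For any function $\lambda$, the system
\begin{gather*}
E_p+\frac{\lambda}{\rho c^2}\bH\cdot E_u-\lambda\dv\bH=0,\qquad E_u+\lambda\rho(\bH E_p-E_H)=0,\\
E_H-\lambda E_u-\lambda\bH\dv\bH=0,\qquad DS=0
\end{gather*}
is symmetric in $(p,\bu,\bH,S)$; here $\rho$ and $c$ are those of the solution. By a congruence it becomes a symmetric system $\mathcal B_0\partial_t\U+\sum_j\mathcal B_j\partial_j\U=0$, with $\mathcal B_j=\mathcal B_j(\U,\lambda)$. One has $\mathcal B_0>0$ if $\lambda^2(\rho+|\bH|^2/c^2)<1$. At points where $\partial_t\varphi=\bu\cdot N$ and $\bH\cdot N=0$,
\begin{equation}\label{form}
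\mathbf V\cdot\Big(\sum_jN_j\mathcal B_j-\partial_t\varphi\,\mathcal B_0\Big)\mathbf V=2\dot q\,(\dot\bu-\lambda\dot\bH)\cdot N
\end{equation}
for every $\mathbf V=(\dot q,\dot\bu,\dot\bH,\dot S)$.

Let \eqref{T} hold, let $s=1$, and let $\delta$ be small. Denote the tangential magnetic fields of $\hat\U$ by $\hat h^\pm$. Define $\lambda^\pm(x_1)$ on $[-L,L]$ by
\[
\hat v^+-\lambda^+\hat h^+=\hat v^--\lambda^-\hat h^- .
\]
Then $\mathcal B_0(\U^\pm,\lambda^\pm)$ is uniformly positive. Since $\mathcal B_1(\hat\U,\lambda)\partial_1\hat\U=0$, the difference $\mathbf V=\U-\hat\U$ satisfies
\[
\mathcal B_0\partial_t\mathbf V+\sum_j\mathcal B_j\partial_j\mathbf V=O(|\mathbf V|)\quad\text{in }\Omega^\pm(t),
\]
and the first derivatives of the coefficients are bounded. The boundary form vanishes on the walls. On $\Gamma(t)$, \eqref{form} equals
\[
2\dot q\,\big(\partial_t\varphi+(\hat v-\lambda\hat h)\cdot\nabla'\varphi\big),
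\]
which is the same on the two sides. So the boundary terms cancel in the energy identity for $\sum_\pm\int_{\Omega^\pm(t)}\mathcal B_0\mathbf V\cdot\mathbf V$, and Gr\"onwall's lemma proves (i). The proof of Theorem \ref{thm1} is complete. \qed

\subsection{Proof of Theorem \ref{thm2}}
We regard the solutions $(\U_n,\varphi_n)$ constructed above as solutions in $(-L,L)\times\R^2$.

\smallskip
\noindent\emph{Step 1: localization of the data.} Fix a ball of radius $4R<L$ centered on the plane $x_1=0$. We claim that for large $n$ there are smooth compatible data that equal those of $\U_n$ in the concentric ball of radius $R$, equal $\bar\U$ outside a compact subset of the ball of radius $4R$, and tend to $\bar\U$ in $C^\infty$ as $n\to\infty$.

Take the center as the origin, and use $x_1-\varphi$ as the normal coordinate, still denoted by $x_1$. The magnetic constraints then say that $\tilde\bH=(\bH\cdot N,H_2,H_3)$ is divergence-free and tangent to the plane $x_1=0$. Let $\chi$ be a cut-off function supported in $|\mathbf x|<3R$ and equal to $1$ near $|\mathbf x|\le2R$. We multiply the initial front by $\chi(0,x')$, and the initial perturbations of $q,\bu,S$ by $\chi$. On each side we replace the initial perturbation $K$ of $\tilde\bH$ by $\operatorname{curl}(\chi A)$, where
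\[
A(\mathbf x)=\int_0^1\lambda\,K(\lambda\mathbf x)\times\mathbf x\,d\lambda .
\]
We have $\operatorname{curl}A=K$, and on the plane $x_1=0$ the vector $A$ is normal to the plane. So both constraints are preserved.

It remains to restore compatibility. Compute the time derivatives at $t=0$ from \eqref{MHD} and $\partial_t\varphi=\bu^-\cdot N$. The condition of order $j$ is $\partial_t^j[q]=\partial_t^j[\bu\cdot N]=0$ on $x_1=0$. It involves normal derivatives of the data of order at most $j$. The condition of order zero is met by changing the traces of $q^+$ and $u_1^+$. Once it holds, the equations on the front give
\[
\partial_tq=-(\rho c^2+|\bH|^2)\,\partial_1\bu\cdot N+\cdots,\qquad \partial_t\bu\cdot N=-\rho^{-1}|N|^2\partial_1q+\cdots,
\]
where the dots contain no normal derivatives. Hence the normal derivatives of order $j$ on the $+$ side enter the condition of order $j$ through an invertible linear map of $(\partial_1^jq^+,\partial_1^j\bu^+\cdot N)$.

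We can therefore determine successively corrections $g_j(x')$ to the traces of $\partial_1^j(q^+,u_1^+)$ that make all the conditions hold. Each $g_j(x')$ is a smooth function of finitely many derivatives of the cut-off data at $(0,x')$. So $g_j$ vanishes for $|x'|\le2R$ and for $|x'|\ge3R$, where the data are already compatible, and $g_j\to0$ in $C^\infty$ as $n\to\infty$. We add to $(q^+,u_1^+)$ the Borel sum
\[
\sum_{j\ge0}g_j(x')\,\frac{x_1^j}{j!}\,\chi_0(x_1/\delta_j),
\]
where $\chi_0\in C_0^\infty(-1,1)$ equals $1$ near $0$. The numbers $\delta_j\le R$ can be chosen independently of $n$ so that the $j$-th term has $C^{j-1}$ norm at most $2^{-j}$ for $j\ge1$. The sum then tends to zero in $C^\infty$, and the claim is proved.

\smallskip
\noindent\emph{Step 2: superposition.} Choose disjoint balls of radii $4R_i$, $i\ge1$, centered on $x_1=0$, contained in $|\mathbf x|<\delta$ and converging to the origin. In the $i$-th ball we use the data of Step 1 with an index $n_i\ge i$. We take $n_i$ so large that these data are within $2^{-i}\delta$ of $\bar\U$ in $C^{s+i}$, and that $T_{n_i}$, $1/k_{n_i}$ and $1/n_i$ are at most $R_i/i$. The resulting data are smooth and compatible, and they have the required size and support.

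Suppose that they admit a locally unique smooth solution $(\U,\varphi)$, with speed $V$. For large $i$, we then have $\varphi(T_{n_i},\cdot)=\varphi_{n_i}(T_{n_i},\cdot)$ on the disc of radius $R_i/2$ about the $i$-th center. This disc contains a full period of $\varphi_{n_i}$. So a fifth derivative of $\varphi$ is of size $\gtrsim n_i$ somewhere in it. These points converge to $(t,x')=(0,0)$, which contradicts the smoothness of $\varphi$. \qed

\appendix
\section{Proof of Theorem \ref{thm3}}\label{app}

We first locate the unstable roots, by an argument similar to that of Howard's semicircle theorem \cite{Howard}. For $\Im Z>0$ put $\vartheta_j=-\arg(c_j^2-Z)$, $j\in\{t,s,a,f\}$. Then $\pi>\vartheta_t\ge\vartheta_s\ge\vartheta_a\ge\vartheta_f>0$, and by \eqref{mG},
\begin{equation}\label{arg}
-\arg G=\vartheta_a+\tfrac12(\vartheta_t-\vartheta_s-\vartheta_f)\in(0,\vartheta_t).
\end{equation}

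\begin{lemma}\label{loc}
If $w\ge0$, $\Im z>0$ and $\Delta_0(z)=0$, then
\[
w>c_t^++c_t^-,\qquad \Re z>0,\qquad |z|\le2(w-c_t^-).
\]
\end{lemma}
\begin{proof}
By \eqref{arg}, $G=K(c_t^2-Z)+K'$ with real numbers $K>0$ and $K'\ge0$. By conjugation this also holds for $\Im Z<0$, and it is trivial for $Z<0$. Dividing the equation $\Delta_0=0$ by $K_++K_-$, we may assume that $K_++K_-=1$. Its imaginary part gives $\Re z=K_-w$. Its real part then gives
\[
(\Im z)^2+K_+(c_t^+)^2+K_-(c_t^-)^2\le K_+K_-w^2 .
\]
Hence $w^2>(c_t^+)^2/K_-+(c_t^-)^2/K_+\ge(c_t^++c_t^-)^2$. We also obtain $K_-w^2\le w^2-(c_t^-)^2$ and $|z|^2\le K_-(w^2-(c_t^-)^2)$. Therefore $|z|\le(w^2-(c_t^-)^2)/w\le2(w-c_t^-)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
By symmetry we may assume $|\lambda^-|=a^-$ and $|\lambda^+|<a^+$. Suppose that there is a sequence of planar sheets tending to $\bar\U$, with directions $e$ and roots $z$ of $\Delta_0$ in the upper half-plane. We omit the index of the sequence. Replacing $(e,z)$ by $(-e,-\bar z)$ if necessary, we have $w\ge0$. We may also assume that the directions converge.

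By Lemma \ref{loc}, in the limit
\[
a^+|\bar h_e^+|+c_t^-\le w\le|\lambda^+||\bar h^+_e|+c_t^- .
\]
So in the limit $\bar h_e^+=0$ and $w=c_t^->0$. Consequently $z\to0$ and $c_a^+\to0$.

On the $-$ side, $Z=(z-w)^2$ tends to $(c_t^-)^2$, and $-\Im Z\approx\Im z$. Since $c_t^-<c_s^-$ in the limit, we can write $G^-=\zeta\,g(Z)$. Here $\zeta=((c_t^-)^2-Z)^{1/2}\to0$, and $g$ is holomorphic and bounded in a fixed disc and uniformly positive on its real diameter. Both $\Re\zeta$ and $\Im\zeta$ are at least $|\Im Z|/(2|\zeta|)$. It follows that $\Re G^->0$ and $\Im G^-/\Im z\to\infty$. Since $G^+=-G^-$, we get
\begin{equation}\label{contra}
\Re G^+<0,\qquad |\Im G^+|/\Im z\to\infty .
\end{equation}

On the $+$ side we omit the superscript. Now $Z=z^2\to0$ and $0<\Im Z=o(\Im z)$. With $b=c_s^2-c_t^2$,
\[
G=\rho c_0\,(c_f^2-Z)^{-1/2}\,(c_a^2-Z)\Big(1+\frac{b}{Z-c_s^2}\Big)^{1/2}.
\]
If $c_a=0$, then $b=0$ and $|\Im G|\lesssim\Im Z$, contrary to \eqref{contra}. Otherwise, as in \eqref{thin}, $b=o(c_a^2-c_s^2)$, and there are two possibilities.

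Suppose that $\Re Z\ge\frac12(c_s^2+c_a^2)$. In this half-plane $|Z-c_s^2|\ge\max\{|c_a^2-Z|,2b\}$. So for small $|Z|$ the derivative $dG/dZ$ is bounded there, and $G$ is real on the real axis. Again $|\Im G|\lesssim\Im Z$, contrary to \eqref{contra}.

Suppose that $\Re Z\le\frac12(c_s^2+c_a^2)$. The number $\vartheta_t-\vartheta_s$ is the angle under which a real segment of length $b$ is seen from $Z$. So \eqref{arg} gives
\[
0<-\arg G\le\arctan\frac{2\Im Z}{c_a^2-c_s^2}+\arctan\frac{b}{2\Im Z}\le\frac\pi2 .
\]
Then $\Re G\ge0$, which also contradicts \eqref{contra}.

Thus all planar sheets near $\bar\U$ are weakly stable. Those with $|\lambda^-|>a^-$ form a nonempty open set on which \eqref{T} fails.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AM} M. Artola, A. J. Majda, Nonlinear development of instabilities in supersonic vortex sheets. I. The basic kink modes, \emph{Phys. D} 28 (1987), 253--281.

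\bibitem{CW} G.-Q. Chen, Y.-G. Wang, Existence and stability of compressible current-vortex sheets in three-dimensional magnetohydrodynamics, \emph{Arch. Ration. Mech. Anal.} 187 (2008), 369--408.

\bibitem{CG} J.-F. Coulombel, O. Gu\`es, Geometric optics expansions with amplification for hyperbolic boundary value problems: linear problems, \emph{Ann. Inst. Fourier} 60 (2010), 2183--2233.

\bibitem{CMST} J.-F. Coulombel, A. Morando, P. Secchi, P. Trebeschi, A priori estimates for 3D incompressible current-vortex sheets, \emph{Comm. Math. Phys.} 311 (2012), 247--275.

\bibitem{CS} J.-F. Coulombel, P. Secchi, Nonlinear compressible vortex sheets in two space dimensions, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 41 (2008), 85--139.

\bibitem{CT} D. W. Crews, J. C. Turner, On the ideal magnetohydrodynamic stability of the sheared-flow Z pinch, arXiv:2608.00291.

\bibitem{Fejer} J. A. Fejer, Hydromagnetic stability at a fluid velocity discontinuity between compressible fluids, \emph{Phys. Fluids} 7 (1964), 499--503.

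\bibitem{Grenier} E. Grenier, On the nonlinear instability of Euler and Prandtl equations, \emph{Comm. Pure Appl. Math.} 53 (2000), 1067--1091.

\bibitem{Howard} L. N. Howard, Note on a paper of John W. Miles, \emph{J. Fluid Mech.} 10 (1961), 509--512.

\bibitem{I75} M. Ikawa, Sur les probl\`emes mixtes pour l'\'equation des ondes, \emph{Publ. Res. Inst. Math. Sci.} 10 (1975), 669--690.

\bibitem{I80} M. Ikawa, On the mixed problems for the wave equation in an interior domain. II, \emph{Osaka J. Math.} 17 (1980), 253--279.

\bibitem{KOP} H.-O. Kreiss, O. E. Ortiz, N. A. Petersson, Initial-boundary value problems for second order systems of partial differential equations, arXiv:1012.1065.

\bibitem{Metivier} G. M\'etivier, Remarks on the well-posedness of the nonlinear Cauchy problem, \emph{Contemp. Math.} 368 (2005), 337--356.

\bibitem{Miles} J. W. Miles, On the reflection of sound at an interface of relative motion, \emph{J. Acoust. Soc. Amer.} 29 (1957), 226--228.

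\bibitem{MSTY} A. Morando, P. Secchi, P. Trebeschi, D. Yuan, Nonlinear stability and existence of two-dimensional compressible current-vortex sheets, \emph{Arch. Ration. Mech. Anal.} 247 (2023), Paper No. 50.

\bibitem{SWZ} Y. Sun, W. Wang, Z. Zhang, Nonlinear stability of the current-vortex sheet to the incompressible MHD equations, \emph{Comm. Pure Appl. Math.} 71 (2018), 356--403.

\bibitem{T05} Y. Trakhinin, Existence of compressible current-vortex sheets: variable coefficients linear analysis, \emph{Arch. Ration. Mech. Anal.} 177 (2005), 331--366.

\bibitem{T09} Y. Trakhinin, The existence of current-vortex sheets in ideal compressible magnetohydrodynamics, \emph{Arch. Ration. Mech. Anal.} 191 (2009), 245--310.

\bibitem{WY} Y.-G. Wang, F. Yu, Stabilization effect of magnetic fields on two-dimensional compressible current-vortex sheets, \emph{Arch. Ration. Mech. Anal.} 208 (2013), 341--389.

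\bibitem{Zhang} J. Zhang, On the incompressible limit of current-vortex sheets with or without surface tension, arXiv:2405.00421.

\end{thebibliography}
\end{document}
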